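\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\kk}{\mathsf{k}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HA}{\widehat{\mathcal{A}}}
\newcommand{\HOH}{\mathsf{HH}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\Hom}{\mathop{\mathsf{Hom}}\nolimits}
\newcommand{\RHom}{\mathop{\mathsf{RHom}}\nolimits}
\newcommand{\Ext}{\mathop{\mathsf{Ext}}\nolimits}
\newcommand{\End}{\mathop{\mathsf{End}}\nolimits}
\newcommand{\Cone}{\mathop{\mathsf{Cone}}\nolimits}
\newcommand{\Pic}{\mathop{\mathsf{Pic}}\nolimits}
\newcommand{\Spec}{\mathop{\mathsf{Spec}}\nolimits}
\newcommand{\Proj}{\mathop{\mathsf{Proj}}\nolimits}
\newcommand{\Sym}{\mathop{\mathsf{Sym}}\nolimits}
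\newcommand{\hocolim}{\mathop{\mathsf{hocolim}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Anticanonical elliptic curves and full exceptional collections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth and proper DG-category generated by an anticanonical elliptic curve
has a full exceptional collection. No ambient variety, t-structure or numerical condition is assumed.
The length of the collection, and hence the Hochschild homology of the category, is computed
from the spherical twist on the curve. It follows that Kuznetsov's Nonvanishing Conjecture
and the Jordan--H\"older property hold for these categories. We also show that a noncommutative
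del Pezzo surface of degree $d$, defined by purely categorical axioms, has a full exceptional
collection of length $12-d$, and that $d\le 9$.
\end{abstract}

\maketitle

\section{Introduction}

Hochschild homology is additive with respect to semiorthogonal decompositions.
Kuznetsov conjectured in~\cite{K1} that it is nonzero for every nonzero admissible subcategory
of the derived category of a smooth projective variety. This would have reduced the fullness
of an exceptional collection to a count of its length. The conjecture is false~\cite{BBS,GO},
even for the blowup of the plane in ten general points~\cite{Kr}. On the other hand,
Pirozhkov~\cite{P} proved that every admissible subcategory of $\D^b(\mathbb{P}^2)$ is generated
by an exceptional collection. So one would like to know which intrinsic properties of a category
force it to have a full exceptional collection.

The plane has an anticanonical elliptic curve, and its blowup in ten general points does not.
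Restriction to such a curve is a principal tool in the work of Kuleshov and Orlov~\cite{KO},
of Pirozhkov~\cite{P}, and of Borisov and Kemboi~\cite{BoK}.
The notion makes sense for any smooth and proper DG-category $\CA$. Let $Z$ be an elliptic curve and
$F:\CA\to\D^b(Z)$ a functor, with left and right adjoints $F^*$ and $F^!$. We call $F$ an
{\sf anticanonical curve} in $\CA$ if
$$
T:=\Cone(FF^!\to\id)\ \text{ is an equivalence},
\qquad
\Cone(\id\to F^!F)\cong S_\CA[-1],
$$
where $S_\CA$ is the Serre functor. We say that the curve {\sf generates} $\CA$ if the objects $F^*V$,
$V\in\D^b(Z)$, generate $\CA$ by cones and direct summands. This is automatic if the upper
Serre dimension of $\CA$ is less than $2$. It also holds for $\CO_X^\perp\subset\D^b(X)$
when $X$ is a del Pezzo surface. Our main result is the following.

\begin{theorem}\label{main}
Let $\CA$ be a smooth and proper DG-category over an algebraically closed field of characteristic zero.
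If $\CA$ is generated by an anticanonical curve, then it has a full exceptional collection $E_1,\dots,E_n$.
The objects $V_i=FE_i$ are shifts of stable sheaves, the functor $F$ identifies $\Hom^\bullet(E_i,E_j)$
with $\Hom^\bullet(V_i,V_j)$ for $i<j$, and $T$ is the composition of the spherical twists
in $V_1,\dots,V_n$.
\end{theorem}

The hypotheses pass to admissible subcategories, so the Nonvanishing Conjecture holds for $\CA$.
The theorem also applies to noncommutative surfaces. Let us call a smooth and proper category $\CT$
with an anticanonical curve a {\sf del Pezzo category of degree $d>0$} if
\begin{itemize}
\item $T^{-1}[2]\cong\sigma_*(-\otimes L)$ for an automorphism $\sigma$ of $Z$ and a line bundle $L$ of degree $d$;
\item there is an exceptional object $E\in\CT$ such that the objects $S_\CT^jE$, $j\in\ZZ$, generate $\CT$.
\end{itemize}
For a commutative del Pezzo surface, $L$ is the normal bundle of $Z$ and $E$ is the structure sheaf.

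\begin{theorem}\label{dp}
A del Pezzo category of degree $d$ has a full exceptional collection of length $12-d$
ending with $E$. Moreover, $d\le 9$.
\end{theorem}

Noncommutative planes and their blowups were constructed from elliptic curves in~\cite{ATV,BP,V,AKO}.
Whether such constructions exhaust the surfaces with an ample anticanonical elliptic curve is studied,
in the language of graded algebras, by Rogalski, Sierra and Stafford~\cite{RSS} and by Rains~\cite{R}.
The numerical theory of Kuznetsov~\cite{K2} and of Harder and Thompson~\cite{HT} starts from an exceptional
basis, and the noncommutative minifolds of Loginov and Orlov~\cite{LO} have an exceptional collection
by definition. In Theorems~\ref{main} and~\ref{dp} the existence of the collection is the conclusion.
The factorization of $T$ can be viewed as a mirror counterpart of Lisca's positivity theorem
for Stein fillable open books of genus one~\cite{Li}.

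By induction it is enough to find one exceptional object. We look for objects $a\in\CA$ such that
$Fa$ is stable, and construct them by attaching cells. What happens depends on how far
the ``normal bundle'' $N=T^{-1}[2]$ moves the phases of stable objects. If some phase increases by more than~$1$,
an exceptional object is found directly. If some phase increases by exactly~$1$, then $\CA$ has a
hereditary heart. In the remaining case we show that the objects with a suitable fixed restriction
to $Z$ form an affine surface, and that a copy of $Z$ completes it to a del Pezzo surface $M$ with
$\CA\cong\CO_M^\perp$. Affine moduli spaces of a similar kind occur for Sklyanin planes in~\cite{NS}.

These results fall short of describing where the Nonvanishing Conjecture holds.
They say nothing about Fano threefolds or about surfaces without a smooth anticanonical curve.
We also do not verify our axioms for the graded algebras of~\cite{RSS,R}, and we do not claim to settle
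the ring-theoretic questions posed there.

Section~\ref{prelim} collects the facts we need about spherical functors, elliptic curves and
moduli of objects. Lifts of stable objects are constructed in Section~\ref{lifts},
and exceptional objects in Section~\ref{exc}. The two theorems are proved in Section~\ref{hh}.
Section~\ref{nvc} returns to the Nonvanishing Conjecture.

\section{Preliminaries}\label{prelim}

\subsection{Notations}

We work over an algebraically closed field $\kk$ of characteristic zero.
A {\sf smooth and proper category} is the category $\CA$ of perfect modules over a smooth and proper
DG-algebra $\Gamma$. We write $\HA$ for the derived category of all $\Gamma$-modules.
For a commutative $\kk$-algebra $R$ we write $\CA_R$ for the category of perfect $\Gamma\otimes R$-modules.
Since $\Gamma$ is smooth, a $\Gamma\otimes R$-module which is perfect over $R$ belongs to $\CA_R$.

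All functors are derived and given by bimodules. Functors between smooth and proper categories
have both adjoints, and extend to coproduct preserving functors between the big categories.
Between derived categories of smooth projective varieties they are kernel functors~\cite{To}.
We put $\Hom^i(a,b)=\Hom(a,b[i])$. The Hochschild homology of a smooth and proper category is
finite-dimensional and additive for semiorthogonal decompositions (see~\cite{Ke,K1}).

\subsection{Anticanonical curves}

Let $F:\CA\to\D^b(Z)$ be an anticanonical curve. Put
$$
C=S_\CA[-2],\qquad N=T^{-1}[2].
$$
The functor $F$ is spherical in the sense of~\cite{AL}, and we have distinguished triangles
\begin{equation}\label{tri}
C\xrightarrow{\ t\ }\id\to F^!F,
\qquad
N[-2]\to\id\to FF^*.
\end{equation}
The second one is left adjoint to the triangle defining $T$. If $F$ is the restriction from a surface $X$
to a smooth connected anticanonical curve, then $C=-\otimes\omega_X$ and $N=-\otimes\CO_Z(Z)$.

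\begin{lemma}\label{formulas}
We have $F(t)=0$, $\ FC\cong N^{-1}F$, and $F^*\cong F^!N[-1]$.
\end{lemma}
\begin{proof}
The composition $F\to FF^!F\to F$ is the identity. Hence $F(t)=0$, and the cone $FC[1]$ of the first arrow
is isomorphic to the fiber $TF[-1]$ of the second. This gives the second formula.
Taking left adjoints in $FC^{-1}\cong NF$ we get $CF^*\cong F^*N^{-1}$.
The Serre functor of $Z$ is $[1]$, so $F^!\cong S_\CA F^*[-1]\cong F^*N^{-1}[1]$.
\end{proof}

\begin{lemma}\label{sub}
Let $\alpha:\CB\to\CA$ be the embedding of an admissible subcategory. Then $F\alpha$ is an anticanonical
curve in $\CB$. If $F$ generates $\CA$, then $F\alpha$ generates $\CB$.
For a semiorthogonal decomposition of $\CA$, the twist $T$ is the composition of the twists of the components.
\end{lemma}
\begin{proof}
The first and the last claims hold for every spherical functor whose cotwist is a shift of the Serre
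functor, see~\cite[Proposition~2.1]{A} and~\cite[Theorem~11]{AA}.
The second holds because $(F\alpha)^*=\alpha^*F^*$ and $\alpha^*$ is essentially surjective.
\end{proof}

Composing $F$ with an autoequivalence of $\D^b(Z)$ gives another anticanonical curve and conjugates $N$.
We will use this freely.

\subsection{The derived category of an elliptic curve}\label{ell}

The following facts are standard, see~\cite[Section~3d]{ST} and~\cite[Section~9]{Br}.
An object of $\D^b(Z)$ is {\sf stable} if it is a shift of a stable bundle or of a skyscraper sheaf $\CO_x$.
Equivalently, $\Hom^\bullet(V,V)=\kk\oplus\kk[-1]$. The {\sf phase} $\phi(V)\in(0,1]$ of a stable sheaf is
$\frac1\pi\arg(-\deg V+\sqrt{-1}\operatorname{rk}V)$, and $\phi(V[1])=\phi(V)+1$. For stable $V$ and $W$ we have
\begin{equation}\label{phase}
\Hom(V,W)\ne0\quad\Longrightarrow\quad\phi(V)\le\phi(W)\le\phi(V)+1.
\end{equation}
If $\phi(V)<\phi(W)<\phi(V)+1$, then $\Hom^\bullet(V,W)$ is nonzero and concentrated in degree~$0$.
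If $\phi(V)=\phi(W)$, then every nonzero morphism $V\to W$ is invertible.

Every indecomposable object is taken by some autoequivalence to the structure sheaf $\CO_{mx}$ of a fat point.
The stable objects of a given phase are taken by a suitable autoequivalence to the skyscraper sheaves.
In particular, an object orthogonal to all of them is zero.

An autoequivalence acts on pairs (rank, degree) by an element of $\mathsf{SL}_2(\ZZ)$.
It acts on phases by a compatible increasing homeomorphism of $\RR$ commuting with $\phi\mapsto\phi+1$.
We denote the homeomorphism corresponding to $N$ by $h$, so that
$$
\phi(NV)=h(\phi(V)).
$$
These actions define a homomorphism from the group of autoequivalences to the braid group on three strands.
Let $e$ be its composition with the exponent sum. If $T_V$ denotes the spherical twist in a stable object $V$, then
\begin{equation}\label{e}
e(T_V)=1,\qquad e(\sigma_*(-\otimes L))=\deg L,\qquad e([1])=6.
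\end{equation}

\subsection{Moduli of bricks}

An object $a\in\CA$ is a {\sf brick} if $\Hom^{<0}(a,a)=0$ and $\End(a)=\kk$.

\begin{theorem}[{\cite[Theorem~3.6, Corollaries~3.17 and~3.22]{TV}}]
The bricks of a smooth and proper category form a $\mathbb{G}_m$-gerbe over an algebraic space $\CM$
locally of finite type. The tangent space to $\CM$ at $a$ is $\Hom^1(a,a)$, and $\CM$ is smooth at $a$
if $\Hom^{\ge2}(a,a)=0$.
\end{theorem}

\begin{lemma}\label{sep}
Let $\CU\subset\CM$ be an open subspace. Assume that for all $a,b\in\CU(\kk)$ we have $\Hom^{<0}(a,b)=0$
and every nonzero morphism $a\to b$ is invertible. Then $\CU$ is separated.
\end{lemma}
\begin{proof}
Let $a,b$ be two families of objects of $\CU$ over an affine scheme $B$ of finite type.
The perfect complex $\RHom(a,b)$ on $B$ can be represented by vector bundles in nonnegative degrees.
So the functor of morphisms $a\to b$ is represented by $\Spec\Sym Q$ for a coherent sheaf $Q$.
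The isomorphisms form the complement of the zero section. Hence the base change to $B$ of the diagonal of $\CU$
is $\Proj\Sym Q$, which is proper over $B$.
\end{proof}

Suppose that $M\subset\CM$ is an open subspace which is a smooth projective variety, and that the gerbe is trivial
over $M$. A universal family gives a functor $\Phi:\D^b(M)\to\CA$ taking $\CO_m$ to the corresponding brick $a_m$.
It induces isomorphisms $\Hom^i(\CO_m,\CO_m)\to\Hom^i(a_m,a_m)$ for $i=0,1$.
Let $K\in\D^b(M\times M)$ be the kernel of the functor $\Cone(\id\to\Phi^!\Phi)$. Its derived fibers are given by
\begin{equation}\label{fiber}
K|_{(m,m')}[-\dim M]\cong\Cone\big(\RHom(\CO_m,\CO_{m'})\to\RHom(a_m,a_{m'})\big).
\end{equation}

\section{Lifts of stable objects}\label{lifts}

In this section and the next one, $\CA$ is a smooth and proper category generated by an anticanonical curve $F$.

\subsection{Morphisms between lifts}

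\begin{lemma}\label{compact}
Let $b$ be a $\Gamma\otimes R$-module. If $Fb=0$, then $b=0$.
If $Fb$ is a perfect complex on $Z\times\Spec R$, then $b\in\CA_R$.
\end{lemma}
\begin{proof}
We have $\RHom(F^*V,b)\cong\RHom(V,Fb)$ for all $V\in\D^b(Z)$. This complex is zero in the first case and
perfect over $R$ in the second. Since the objects $F^*V$ generate $\CA$, the same is true for $\RHom(\Gamma,b)=b$.
\end{proof}

\begin{lemma}\label{tower}
Let $a,b\in\CA$. If $\Hom(Fa,N^{-j}Fb)=0$ for all $j\ge0$, then $\Hom(a,b)=0$.
\end{lemma}
\begin{proof}
By Lemma~\ref{formulas} the assumption means that $\Hom(a,F^!FC^jb)=0$ for all $j\ge 0$. By~\eqref{tri}, every morphism
$a\to b$ then factors through the composition $C^mb\to\dots\to Cb\to b$ of $m$ morphisms $t$, for any $m$.
Since $F(t)=0$, each of these morphisms annihilates all maps from the objects $F^*V$.
By induction on $m$, their composition annihilates all maps from an iterated extension of $m$ such objects.
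For large $m$ the object $a$ is a direct summand of such an extension.
\end{proof}

\begin{definition}
A {\sf lift} of a stable object $V\in\D^b(Z)$ is an object $a\in\CA$ with $Fa\cong V$.
\end{definition}

\begin{proposition}\label{homs}
Let $a$ and $b$ be lifts of stable objects $V$ and $W$ of the same phase $\phi$. Then

\noindent$(i)$ $h(\phi)>\phi$;

\noindent$(ii)$ $\Hom^i(a,b)=0$ for $i\ne0,1$, the object $a$ is a brick, and every nonzero morphism $a\to b$ is invertible;

\noindent$(iii)$ if $h(\phi)>\phi+1$, then $a$ is exceptional;

\noindent$(iv)$ the map $\Hom^1(a,a)\to\Hom^1(V,V)$ is zero, and $t$ induces an isomorphism
$$
\Hom^1(a,a)^\vee\cong\Hom^1(a,Ca)\to\Hom^1(a,a).
$$
\end{proposition}
\begin{proof}
Serre duality gives $\Hom^i(a,b)^\vee\cong\Hom(b,Ca[2-i])$. By Lemma~\ref{tower} this space vanishes if
\begin{equation}\label{crit}
\Hom(W,N^{-j}V[2-i])=0\qquad\text{for all $j\ge1$.}
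\end{equation}

$(i)$ If $h(\phi)\le\phi$, then $h^{-j}(\phi)\ge\phi$. By~\eqref{phase}, condition~\eqref{crit} then holds for $i=0$.
Taking $b=a$ we get $\End(a)=0$, a contradiction.

$(ii)$ Now $h^{-j}(\phi)<\phi$ for $j\ge1$, so~\eqref{crit} holds for $i\ge2$.
Lemma~\ref{tower} also gives $\Hom^{<0}(a,b)=0$ and $\Hom(a,Cb)=0$. By~\eqref{tri} the map
$\Hom(a,b)\to\Hom(V,W)$ is injective. So $\End(a)=\kk$, and a nonzero morphism $a\to b$ becomes invertible
after applying $F$. It is invertible by Lemma~\ref{compact}.

$(iii)$ In this case $h^{-j}(\phi)<\phi-1$ for $j\ge 1$, so~\eqref{crit} holds for $i=1$ as well.

$(iv)$ The map $\End(a)\to\End(V)$ is bijective and $\Hom^2(a,a)=0$, so~\eqref{tri} gives an exact sequence
$$
0\to\Hom^1(a,Ca)\to\Hom^1(a,a)\to\Hom^1(V,V)\to\Hom^2(a,Ca)\to0.
$$
Its last two terms are one-dimensional by Serre duality.
\end{proof}

\subsection{Construction of lifts}

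Let $V$ be a stable object of phase $\phi$, and put $W_j=N^jV[-1]$.
We use the same letters for the pullbacks of these objects to $Z\times\Spec R$.
A {\sf $j$-th approximation} of $V$ over $R$ is an object $a_j\in\CA_R$ together with a distinguished triangle
\begin{equation}\label{appr}
V\to Fa_j\to W_j\xrightarrow{\ o_j\ }V[1],
\qquad o_j\in\Hom^2(N^jV,V)\otimes R.
\end{equation}
By~\eqref{tri}, the object $a_1=F^*V$ is a first approximation.

Assume that $o_j=0$. Then the sections $s:W_j\to Fa_j$ of~\eqref{appr} form a torsor under
$\Hom^1(N^jV,V)\otimes R$. Given such a section, let $a_{j+1}$ be the cone of the adjoint morphism $F^*W_j\to a_j$.
The section factors as $W_j\to FF^*W_j\to Fa_j$. The cone of the first arrow is $NW_j[-1]$, the cone of the second is
$Fa_{j+1}$, and the cone of $s$ is $V$. So the octahedron axiom gives a distinguished triangle
$$
V\to Fa_{j+1}\to NW_j=W_{j+1}.
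$$
Thus $a_{j+1}$ is a $(j+1)$-st approximation. Moreover, the map $Fa_j\to Fa_{j+1}$ is the composition of the
projection onto $V$ along $s$ with the map $V\to Fa_{j+1}$.

If the process can be continued indefinitely, put $a=\hocolim a_j$. Then the map $V\to Fa$ is an isomorphism,
and $a\in\CA_R$ by Lemma~\ref{compact}. In particular, we have proved the following.

\begin{lemma}\label{exist}
If $o_1=0$ and $\Hom^2(N^jV,V)=0$ for all $j\ge2$, then $V$ has a lift.
\end{lemma}

\begin{corollary}\label{positive}
We have $h(\phi)>\phi$ for the phase $\phi$ of every stable object.
\end{corollary}
\begin{proof}
Otherwise $h^j(\phi)\le\phi$, so $\Hom^2(N^jV,V)=0$ for all $j\ge1$ by~\eqref{phase}.
Then $V$ has a lift, which contradicts Proposition~\ref{homs}$(i)$.
\end{proof}

\begin{proposition}\label{affine}
Assume that $h^j(\phi)\to+\infty$ as $j\to+\infty$. Then the functor taking $R$ to the set of isomorphism classes of pairs
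$$
a\in\CA_R,\qquad \iota:V\xrightarrow{\ \sim\ }Fa
$$
is represented by an affine scheme $Y_V$ of finite type.
\end{proposition}
\begin{proof}
We construct affine schemes $Y_j$ carrying $j$-th approximations $a_j$, starting from $Y_1=\Spec\kk$.
Let $Y_{j+1}$ be the torsor of sections of~\eqref{appr} over the zero scheme of $o_j$ in $Y_j$.
It is affine of finite type, and its tautological section defines $a_{j+1}$.
For large $j$ the spaces $\Hom^1(N^jV,V)$ and $\Hom^2(N^jV,V)$ vanish by~\eqref{phase}.
So the schemes $Y_j$ stabilize to a scheme $Y_V$. An $R$-point of $Y_V$ gives a pair $(a,\iota)$
with $a=\hocolim a_j$.

Conversely, let $(a,\iota)$ be a pair over $R$, and let $f_1:a_1\to a$ be adjoint to $\iota$.
Suppose that we have constructed an $R$-point of $Y_j$ and a morphism $f_j:a_j\to a$ such that the composition
$V\to Fa_j\to Fa$ equals $\iota$. Then~\eqref{appr} splits, and it has a unique section $s$ with
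$Ff_j\circ s=0$. By adjunction, this equality holds if and only if $f_j$ extends to a morphism $f_{j+1}:a_{j+1}\to a$.
The extension is unique, because
$$
\Hom(F^*W_j[1],a)\cong\Hom(N^jV,V)\otimes R=0
$$
by Corollary~\ref{positive}. In this way we obtain an $R$-point of $Y_V$ and a morphism $\hocolim a_j\to a$.
The morphism becomes invertible after applying $F$, hence is invertible by Lemma~\ref{compact}.
By the uniqueness at each step, the two constructions are mutually inverse. They are compatible with base change.
\end{proof}

\section{Exceptional objects}\label{exc}

Here we prove the key step.

\begin{theorem}\label{one}
If $\CA\ne0$, then $\CA$ contains an exceptional object.
\end{theorem}

By Corollary~\ref{positive} at least one of the following holds, where $\phi$ runs over the phases of stable objects:
$$
h(\phi)>\phi+1\ \text{for some $\phi$};\qquad
h(\phi)=\phi+1\ \text{for some $\phi$};\qquad
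\phi<h(\phi)<\phi+1\ \text{for all $\phi$}.
$$
These cases are treated in Propositions~\ref{case1}, \ref{case2} and~\ref{case3}.

\subsection{The rigid case}

\begin{proposition}\label{case1}
If $\CA\ne0$ and $h(\phi)>\phi+1$ for the phase $\phi$ of some stable object, then $\CA$ contains an exceptional object.
\end{proposition}
\begin{proof}
There is a stable $V$ of phase $\phi$ with $G:=F^*V\ne0$. Otherwise the image of $F$ would be orthogonal
to all stable objects of this phase, so $F=0$ and $\CA=0$.

For $j\ge2$ we have $h^j(\phi)>\phi+2$, hence $\Hom^2(N^jV,V)=0$. If $o_1=0$, then $V$ has a lift
by Lemma~\ref{exist}, and this lift is exceptional by Proposition~\ref{homs}$(iii)$.

Assume that $o_1:NV\to V[2]$ is nonzero. It is not invertible, since $FG\ne0$. Therefore
$\phi+1<h(\phi)<\phi+2$. Consider the triangle
$$
\RHom(V,NV[-2])\to\RHom(V,V)\to\RHom(G,G)
$$
obtained from~\eqref{tri}. Its first term is concentrated in degree $1$. In this degree the first map is
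Serre dual to the map $\End(V)\to\Hom(NV[-2],V)$ taking $\id_V$ to $\pm o_1$, so it is surjective.
Thus $\Hom^\bullet(G,G)$ is concentrated in degree $0$.

Let $a$ be an indecomposable summand of $G$. For $i=0,1$ we have
$\Hom^i(a,Ca)\cong\Hom^{2-i}(a,a)^\vee=0$, so $\End(a)\cong\End(Fa)$ by~\eqref{tri}.
Hence $Fa$ is indecomposable, and we may assume that $Fa=\CO_{mx}$. Then $\RHom(a,a)$ is quasiisomorphic
to the algebra $\Lambda=\kk[u]/u^m$, and the functor
$$
-\otimes_\Lambda a:\D(\Lambda)\to\HA
$$
is fully faithful. Put $b=\kk\otimes_\Lambda a$. Since $\CO_{mx}$ is free over $\Lambda$, we have $Fb\cong\CO_x$.
By Lemma~\ref{compact} the object $b$ lies in $\CA$. So the space $\Ext^\bullet_\Lambda(\kk,\kk)\cong\Hom^\bullet(b,b)$
is finite-dimensional. This forces $m=1$, which means that $a$ is exceptional.
\end{proof}

\subsection{The hereditary case}

\begin{proposition}\label{case2}
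If $h(\phi)=\phi+1$ for the phase $\phi$ of some stable object, then $\CA$ contains an exceptional object.
\end{proposition}
\begin{proof}
We may assume that $\phi=1$. Then $N[-1]$ preserves the interval of phases $(0,1]$, so it is t-exact
and permutes the skyscraper sheaves. By~\eqref{tri} the functor $FF^*$ is t-exact, and $FF^*\CO_x$ is a sheaf of length~$2$.

Consider the t-structure on $\HA$ whose nonpositive part is generated under colimits and extensions by the
objects $F^*V$, where $V$ is a coherent sheaf (see~\cite[Proposition~1.4.4.11]{Lu}). The functor $F$ is left t-exact by
adjunction. It is right t-exact because $FF^*$ is. By Lemma~\ref{compact} the t-structure restricts to $\CA$,
and its heart $\CH$ consists of the objects $a\in\CA$ such that $Fa$ is a sheaf.
The functor $\tau=S_\CA[-1]$ satisfies $F\tau\cong N^{-1}[1]F$, so it is an autoequivalence of $\CH$.
For $a,b\in\CH$, Serre duality gives
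$$
\Hom^{\ge2}(a,b)=0,\qquad \Hom^1(a,b)\cong\Hom(b,\tau a)^\vee.
$$

Suppose that $\CA$ has no exceptional objects. Then every simple object $a\in\CH$ has $\Hom^1(a,a)\ne0$, hence $\tau a\cong a$.
It follows that for simple $a$ and $b$ we have
\begin{equation}\label{simples}
\Hom^\bullet(a,a)=\kk\oplus\kk[-1],
\qquad
\Hom^\bullet(a,b)=0\quad\text{if $a\not\cong b$}.
\end{equation}
Let $\CM_\ell\subset\CM$ be the open subspace of bricks $a$ such that $Fa$ is a sheaf of length $\ell$.

An object $a$ with $Fa\cong\CO_x$ is simple. So $\CM_1$ is smooth of dimension one, or empty.
By Proposition~\ref{homs}$(iv)$ the morphism $\CM_1\to Z$ induced by $F$ has zero differential, so it is locally constant.
On the other hand, its fiber over $x$ is finite, since it consists of simple quotients of the object $F^*\CO_x$,
which has finite length. Therefore $\CM_1$ is empty.

Consequently, every object $a$ such that $Fa$ is a sheaf of length $2$ is simple.
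By~\eqref{simples} and Lemma~\ref{sep}, the space $\CM_2$ is smooth, separated and one-dimensional.
The objects $F^*\CO_x$ define a morphism $\pi:Z\to\CM_2$. Its fibers are finite, since $x$ lies in the
support of $FF^*\CO_x$. So its image is a connected component $M$ of $\CM_2$, and $M$ is a smooth projective curve.

By Tsen's theorem there is a universal family on $M$. The corresponding functor $\Phi:\D^b(M)\to\CA$ is fully faithful
by~\eqref{fiber} and~\eqref{simples}. Its image is admissible and contains all $F^*\CO_x$.
An object right orthogonal to all $F^*\CO_x$ is annihilated by $F$, hence is zero. Thus $\Phi$ is an equivalence.
As $\CA$ has no exceptional objects, $M$ is not rational. So $M$ has genus one and $\pi$ is \'etale.

Identify $\CA$ with $\D^b(M)$. The kernel functor $F^*$ takes $\CO_x$ to $\CO_{\pi(x)}$, so
$F^*\cong\pi_*(-\otimes L)$ for a line bundle $L$ on $Z$ (see~\cite[Corollary~5.23]{H}).
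Then $F\cong L^{-1}\otimes\pi^*(-)$ and $F^!F(\CO_M)\cong\pi_*\CO_Z$. Since $\pi$ is a connected abelian \'etale covering,
this is a direct sum of pairwise nonisomorphic line bundles of degree zero.
But $C\cong[-1]$, so by~\eqref{tri} it is an extension of $\CO_M$ by $\CO_M$. This is a contradiction.
\end{proof}

\subsection{The del Pezzo case}

\begin{proposition}\label{case3}
If $\phi<h(\phi)<\phi+1$ for the phases $\phi$ of all stable objects, then $\CA\cong\CO_M^\perp\subset\D^b(M)$
for a del Pezzo surface $M$. In particular, $\CA$ contains an exceptional object.
\end{proposition}
\begin{proof}
We construct $M$ as a moduli space of objects of $\CA$.

{\bf Step 1. A normalization.}
The integral binary quadratic form $\chi(v,Nv)$ on the lattice of pairs (rank, degree) is positive on the classes of stable objects,
hence on all nonzero vectors. So it is positive definite. Its discriminant is $(\operatorname{tr}N)^2-4$,
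which must be $-3$ or $-4$. A positive definite form of such discriminant represents $1$.
So there is a stable $V$ with $\Hom^\bullet(V,NV)=\kk$.

We may assume that $V=\CO_Z$, so that $NV$ has degree $1$. The twist $T_{\CO_Z}$ fixes $\CO_Z$ and acts on the lattice
by $(r,d)\mapsto(r-d,d)$. Applying a power of it, we may also assume that $NV$ has rank $0$.
The phase of $NV$ lies in $(\frac12,\frac32)$, so $NV$ is a skyscraper sheaf. The same is then true for $NL$ for every $L\in\Pic^0Z$.
As $\Hom^2(NL,L)=0$, the triangle~\eqref{tri} gives
\begin{equation}\label{split}
FF^*L\cong L\oplus NL[-1].
\end{equation}
Note also that $N^{12}$ acts trivially on the lattice. So $h^{12}$ is a translation by a positive integer, and
Proposition~\ref{affine} applies to every stable object.

{\bf Step 2. A family of bricks.}
Let $\CU^\circ$ be the set of lifts of line bundles of degree $-1$. Let $D$ be the set of objects $F^*L$ with $L\in\Pic^0Z$,
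and put $\CU=\CU^\circ\sqcup D$. For $a\in\CU^\circ$ and $L,L'\in\Pic^0Z$, Lemma~\ref{formulas} and~\eqref{split} give
\begin{align*}
\Hom^\bullet(F^*L,F^*L')&\cong\Hom^\bullet(L,L')\oplus\kk[-1],\\
\Hom^\bullet(F^*L,a)&\cong\Hom^\bullet(L,Fa)\cong\kk[-1],\\
\Hom^\bullet(a,F^*L)&\cong\Hom^\bullet(Fa,NL[-1])\cong\kk[-1].
\end{align*}
Together with Proposition~\ref{homs}$(ii)$ this shows that $\CU$ consists of bricks. It also shows that for $a,b\in\CU$ we have
$\Hom^i(a,b)=0$ for $i\ne0,1$, and that every nonzero morphism $a\to b$ is invertible.

The subset $\CU^\circ\subset\CM$ is open. We claim that $\CU$ is open as well. Consider the following open conditions
on a brick $a$: the object $Fa$ has rank $1$ and degree $-1$, it is locally a complex of vector bundles in degrees $0$ and $1$,
and its cohomology in degree $1$ has length at most one. They hold on $\CU$. A brick satisfying them either lies in $\CU^\circ$,
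or has $Fa\cong L\oplus\CO_x[-1]$ for some $L\in\Pic^0Z$ and $x\in Z$. The second case occurs exactly when
$\Hom(F^*L,a)\ne0$ for some $L\in\Pic^0Z$. Such $L$ is unique, and the space $\Hom(F^*L,a)$ is one-dimensional.

The pairs $(L,a)$ of this kind form a closed subset. On it, with the reduced structure, the spaces $\Hom(F^*L,a)$ form a line bundle.
So the pairs for which a nonzero morphism $F^*L\to a$ is not invertible also form a closed subset.
Since $\Pic^0Z$ is proper, the corresponding bricks $a$ form a closed subset of the open set under consideration.
Its complement is $\CU$, which proves the claim.

So $\CU$ is a smooth algebraic space, and it is separated by Lemma~\ref{sep}. The first of the three formulas above shows that
the morphism $\Pic^0Z\to\CU$, $L\mapsto F^*L$, is injective on points and on tangent vectors.
Hence $D$ is a smooth closed curve of genus one in $\CU$.
Let $M$ be the connected component of $\CU$ containing $D$. The Euler characteristic $\chi(a,b)$ is constant on $M\times M$,
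and equals $-1$ on $D\times D$. So for $a,b\in M$ we have
\begin{equation}\label{ideal}
\Hom^\bullet(a,a)=\kk\oplus\kk^2[-1],
\qquad
\Hom^\bullet(a,b)=\kk[-1]\quad\text{if $a\not\cong b$}.
\end{equation}
In particular, $\dim M=2$.

{\bf Step 3. The space $M$ is a del Pezzo surface.}
The space $M^\circ=M\setminus D$ is connected, and it is open and closed in $\CU^\circ$.
The morphism $\CU^\circ\to\Pic^{-1}Z$ induced by $F$ has zero differential by Proposition~\ref{homs}$(iv)$.
So it is constant on $M^\circ$, with value $U$, say. Two isomorphisms $U\to Fa$ differ by a scalar, hence by an automorphism of $a$.
So the fiber over $U$ is the scheme $Y_U$ of Proposition~\ref{affine}.
Thus $M^\circ$ is open and closed in $Y_U$, hence is an affine surface. It follows that $M$ is of finite type.

By Nagata's theorem for algebraic spaces~\cite{CLO} and resolution of singularities, $M$ is open in a smooth proper connected algebraic space
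$\overline{M}$ of dimension two. Such a space is a projective surface~\cite[V.4]{Kn}.
By Goodman's theorem~\cite{Go}, the complement of a nonempty affine open subset of a smooth projective surface
is the support of an effective ample divisor. In particular, it is connected. In our case
$$
\overline{M}\setminus M^\circ=D\sqcup(\overline{M}\setminus M),
$$
and both parts are closed. Therefore $M=\overline{M}$ and $D$ is ample.

Serre duality and the morphism $t$ are given by bimodule maps, so they apply in families.
By Proposition~\ref{homs}$(iv)$ they give an isomorphism between the cotangent and the tangent bundles of $M^\circ$.
So $2K_M$ is linearly equivalent to a multiple of $D$. By adjunction $(K_M+D)\cdot D=0$.
Since $D^2>0$, the class $-K_M$ is numerically equivalent to $D$. So $M$ is a del Pezzo surface, and in particular is rational.

{\bf Step 4. The equivalence.}
The lines $\det\RHom(F^*\CO_Z,a)$ form a line bundle of weight $-1$ on the gerbe over $M$, so the gerbe is trivial.
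Let $\Phi:\D^b(M)\to\CA$ be the functor given by a universal family. By~\eqref{ideal}, the right-hand side
of~\eqref{fiber} equals $\kk[-1]$ at every point of $M\times M$. On the diagonal it comes from $\Hom^2(\CO_m,\CO_m)$.
So $K[-1]$ is a line bundle. Since $M$ is rational, it has the form $L_1\boxtimes L_2$.

The functor $\Phi^!\Phi$ is therefore given by the cone of a morphism $L_1\boxtimes L_2\to\Delta_*\CO_M$.
This morphism is a section of $(L_1\otimes L_2)^{-1}$. The section does not vanish at any point $m$, because the induced map
$\Hom^2(\CO_m,L_1\otimes L_2|_m)\to\Hom^2(\CO_m,\CO_m)$ is surjective, as $\Hom^2(a_m,a_m)=0$.
So $L_2\cong L_1^{-1}$ and
$$
\Phi^!\Phi(P)\cong\Cone\big(\Hom^\bullet(L_1,P)\otimes L_1\to P\big)
\qquad\text{for all $P\in\D^b(M)$.}
$$
It follows that $\Phi(L_1)=0$ and that $\Phi$ is fully faithful on $L_1^\perp$. The admissible subcategory $\Phi(L_1^\perp)$
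contains the whole image of $\Phi$, in particular all $F^*L$ with $L\in\Pic^0Z$. An object right orthogonal to these is annihilated
by $F$, hence is zero. So $\CA\cong L_1^\perp\cong\CO_M^\perp$.

Finally, if $\ell\subset M$ is a smooth rational curve, then $\CO_M(-\ell)$ is an exceptional object of $\CO_M^\perp$.
\end{proof}

This completes the proof of Theorem~\ref{one}.

\section{Exceptional collections and Hochschild homology}\label{hh}

\subsection{Categories generated by a curve}

\begin{proof}[Proof of Theorem~\ref{main}]
We use induction on $\dim\HOH_\bullet(\CA)$. If $\CA\ne0$, it contains an exceptional object $E$ by Theorem~\ref{one}.
The category $E^\perp$ is smooth and proper, and by Lemma~\ref{sub} it is generated by an anticanonical curve.
By additivity, $\dim\HOH_\bullet(E^\perp)=\dim\HOH_\bullet(\CA)-1$. So $E^\perp$ has a full exceptional collection,
and hence so does $\CA=\langle E^\perp,E\rangle$.

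Let $E_1,\dots,E_n$ be this collection. By~\eqref{tri} and Serre duality we have triangles
$$
\RHom(E_j,E_i)^\vee[-2]\to\RHom(E_i,E_j)\to\RHom(V_i,V_j).
$$
For $i=j$ they show that $V_i$ is stable. For $i<j$ the first term vanishes.
The twist of the component $\langle E_i\rangle$ is $T_{V_i}$, so $T\cong T_{V_1}\circ\dots\circ T_{V_n}$ by Lemma~\ref{sub}.
\end{proof}

\begin{corollary}\label{noether}
If $\CA$ is a smooth and proper category generated by an anticanonical curve, then
$$
\HOH_\bullet(\CA)=\HOH_0(\CA)\cong\kk^{e(T)},\qquad K_0(\CA)\cong\ZZ^{e(T)}.
$$
Moreover, $\CA$ is an admissible subcategory of the derived category of a smooth projective variety.
\end{corollary}
\begin{proof}
By~\eqref{e} we have $n=e(T)$, and the formulas follow by additivity.
The last claim holds for every proper DG-category with a full exceptional collection, by~\cite[Theorem~5.8]{O}.
\end{proof}

Recall from~\cite{EL} that the {\sf upper Serre dimension} of a smooth and proper category with a generator $G$ is
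$\limsup_{m\to\infty}\big(-\frac1m\min\{i\mid\Hom^i(G,S^mG)\ne0\}\big)$.

\begin{corollary}
A smooth and proper category $\CA$ of upper Serre dimension less than $2$ which has an anticanonical curve
has a full exceptional collection.
\end{corollary}
\begin{proof}
For large $m$ we have $\Hom(C^mG,G)\cong\Hom^{-2m}(G,S_\CA^{m+1}G)^\vee=0$. So $G$ is a direct summand of the cone
of the composition $C^mG\to\dots\to CG\to G$. This cone is an iterated extension of the objects $F^!FC^jG$,
which lie in the image of $F^*$ by Lemma~\ref{formulas}. Hence the curve generates $\CA$.
\end{proof}

\subsection{Del Pezzo categories}

The derived category of a surface is not generated by a curve. Theorem~\ref{main} is applied to surfaces
through the following criterion.

\begin{proposition}\label{criterion}
Let $F$ be an anticanonical curve in a smooth and proper category $\CT$. An exceptional collection in $\CT$
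can be extended on the left to a full one, provided that together with the objects $F^*V$ it generates $\CT$.
The length of the full collection is $e(T)$.
\end{proposition}
\begin{proof}
Let $\alpha:\CA\to\CT$ be the embedding of the right orthogonal to the collection. The functor $\alpha^*$ is essentially surjective
and annihilates the collection. So the objects $\alpha^*F^*V$ generate $\CA$.
By Lemma~\ref{sub} and Theorem~\ref{main}, the category $\CA$ has a full exceptional collection.
The length of the resulting collection in $\CT$ is computed by Lemma~\ref{sub} and~\eqref{e}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dp}]
By~\eqref{tri} and Lemma~\ref{formulas}, the cone of $t:C^{j+1}E\to C^jE$ lies in the image of $F^*$ for every $j\in\ZZ$.
So the subcategory generated by $E$ and the objects $F^*V$ contains all $S_\CT^jE$, hence equals $\CT$.
By Proposition~\ref{criterion} there is a full exceptional collection ending with $E$. By~\eqref{e} its length is
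$$
n=e(T)=e([2])-e(\sigma_*(-\otimes L))=12-d.
$$

The functor $T$ is a composition of $n$ spherical twists. Each of them is conjugate to $T_{\CO_x}\cong-\otimes\CO_Z(x)$,
so it increases every phase by less than $1$. But $T$ increases the phase of a skyscraper sheaf by $2$.
Therefore $n\ge3$, that is, $d\le9$.
\end{proof}

\section{The Nonvanishing Conjecture}\label{nvc}

For the categories considered here we obtain Conjecture~9.1 of~\cite{K1}, the fullness criterion and
the chain condition deduced from it there, and the Jordan--H\"older property.

\begin{corollary}
Let $\CA$ be a smooth and proper category generated by an anticanonical curve. Then

\noindent$(i)$ every admissible subcategory $\CB\subset\CA$ is generated by an exceptional collection,
and $\HOH_0(\CB)=0$ implies $\CB=0$;

\noindent$(ii)$ every semiorthogonal decomposition of $\CA$ can be refined to a full exceptional collection,
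and every exceptional collection of length $e(T)$ is full;

\noindent$(iii)$ a strictly increasing chain of admissible subcategories of $\CA$ has at most $e(T)$ steps.
\end{corollary}
\begin{proof}
By Lemma~\ref{sub}, Theorem~\ref{main} applies to every admissible subcategory. This gives $(i)$ and the first part of $(ii)$.
By Corollary~\ref{noether} and additivity, the orthogonal to an exceptional collection of length $e(T)$ has zero
Hochschild homology, so it is zero by $(i)$. Similarly, each step of a strictly increasing chain raises
$\dim\HOH_0$ by at least one, which gives $(iii)$.
\end{proof}

The generation hypothesis cannot simply be dropped from Theorem~\ref{main}. For instance, the zero functor
is an anticanonical curve in the derived category of a K3 surface, which has no exceptional objects.
We do not know whether the existence of the exceptional object $E$ can be removed from
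the definition of a del Pezzo category when the category is indecomposable.

\end{document}
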